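\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\baselineskip=17pt

\title[Embeddability into reflexive spaces]{Equivalence of coarse and uniform embeddability into reflexive Banach spaces using weakly compact bump systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a separable Banach space embeds coarsely into a reflexive space if and only if it embeds uniformly into a reflexive space, if and only if its unit ball does, and that in this case there is a single embedding into a reflexive space which is both uniform and coarse Lipschitz.
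\end{abstract}

\maketitle

\section{Introduction}

Coarse embeddings control only large distances and uniform embeddings only small ones, yet for Banach spaces the two notions often lead to the same answer. Aharoni, Maurey and Mityagin \cite{AMM} determined the Banach spaces which embed uniformly into a Hilbert space, and Randrianarivony \cite{Ran} showed that exactly the same spaces embed coarsely. Embeddability of the unit ball is a weaker condition in that setting. For $2<p<\infty$ the Mazur map takes the ball of $\ell_p$ onto that of $\ell_2$, although $\ell_p$ does not embed coarsely into $\ell_2$ \cite{JR}.

For reflexive targets the theory is due to Kalton \cite{K}. He studied three conditions on a separable Banach space $X$: that $X$ embeds coarsely into a reflexive space, that $X$ embeds uniformly into one, and that the ball $B_X$ embeds uniformly into one. He proved that stable spaces satisfy all three and that $c_0$ satisfies none; see also \cite[Section 4]{GLZ}. The question whether the three conditions are equivalent goes back to that paper. The second trivially implies the third, and it implies the first by a theorem of Rosendal \cite{Ro}. To our knowledge the other implications have remained open. A coarse embedding can be made continuous \cite{Br}, but a Lipschitz map on a net need not have a uniformly continuous extension \cite{Na}. Averaging arguments such as those of \cite{BS} take place in ultrapowers, where reflexivity is lost. We prove that the three conditions are equivalent, and that they imply a much stronger one.

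Our method has a parallel in the linear theory. In \cite{Ca}, which builds on \cite{OSZ}, Causey places a reflexive space inside a space $Z$ with a bimonotone FDD and replaces the norm of $Z$ by a supremum over decompositions into intervals. The resulting space $Z^V$ satisfies a lower estimate by construction, and the main point is that the upper estimate survives. We apply a similar construction to the seminorm given by a single functional. Two analogous estimates turn out to be what is needed for an infimal convolution to preserve weak compactness. Section $2$ fixes notation and states the results we quote. Section $3$ contains this smoothing argument, together with an argument passing from the ball to the whole space. Section $4$ treats an ordinal index, and the main results are proved in Section $5$.

Call a continuous, increasing function $\gamma:[0,\infty)\to[0,\infty)$ a \emph{gauge} if $\gamma(0)=0$, $\gamma(t)\geq t$ for all $t$, and $t/\gamma(t)\to 0$ as $t\to 0$. An example is $\gamma(t)=\max\{t,t^s\}$ with $0<s<1$.

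\begin{theorem}\label{main1}
For a separable Banach space $X$, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ embeds coarsely into a reflexive Banach space.
\item $X$ embeds uniformly into a reflexive Banach space.
\item $B_X$ embeds uniformly into a reflexive Banach space.
\item There are $0<\delta<R$ and a relatively weakly compact family $(k_z)_{z\in X}$ of $[0,1]$-valued functions in $\ell_\infty(X)$ such that $k_z(x)=1$ when $\|x-z\|\leq\delta$ and $k_z(x)=0$ when $\|x-z\|\geq R$.
\item For every gauge $\gamma$ there are a separable, reflexive space $Y$, a constant $C$ and a map $\Phi:X\to Y$ such that for all $x,y\in X$,
$$\|x-y\|\leq\|\Phi(x)-\Phi(y)\|\leq C\gamma(\|x-y\|).$$
\end{enumerate}
\end{theorem}

Condition (iii) can often be verified with a Mazur map. Condition (iv) asks for no continuity, so it can be combined with discontinuous selections. These two observations give the next result.

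\begin{theorem}\label{main2}
A separable Banach space $X$ satisfies the conditions of Theorem \ref{main1} in each of the following cases.
\begin{enumerate}[(a)]
\item $X$ has a closed subspace $X_0$ such that $X_0$ and $X/X_0$ both satisfy them.
\item $X$ is a Banach lattice containing no isomorphic copy of $c_0$.
\item $X$ is the predual of a von Neumann algebra.
\end{enumerate}
\end{theorem}

Finally, we show that the targets in Theorem \ref{main1} cannot be confined to any of the classes
$$\mathcal{C}_\alpha=\{Y: Y\text{ separable and reflexive},\ Sz(Y),Sz(Y^*)\leq\omega^\alpha\}$$
considered in \cite{Ca}, even if $X$ is stable.

\begin{theorem}\label{main3}
For every $\alpha<\omega_1$ there is a separable, reflexive, stable Banach space which embeds neither coarsely nor uniformly into any member of $\mathcal{C}_\alpha$.
\end{theorem}

The case $\alpha=1$ gives a negative answer to \cite[Problem 2]{Ba}. That problem asks whether every stable metric space embeds, coarsely and uniformly at once, into a reflexive space which is asymptotically uniformly smooth and asymptotically uniformly convex.

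\section{Definitions and Notation}

All Banach spaces are real. In a metric space, $B(z,r)$ is the closed ball with center $z$ and radius $r$. For a map $u$ from a metric space $(M,d)$ into a Banach space, put
\begin{align*}
\Omega_u(t)&=\sup\{\|u(x)-u(y)\|:d(x,y)\leq t\},\\
\rho_u(t)&=\inf\{\|u(x)-u(y)\|:d(x,y)\geq t\}.
\end{align*}
The map $u$ is a \emph{coarse embedding} if $\Omega_u$ is finite and $\rho_u(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\Omega_u(t)\to0$ as $t\to0$ and $\rho_u(t)>0$ for all $t>0$. It is a \emph{coarse Lipschitz embedding} if both moduli are comparable to $t$ for large $t$. A metric space is \emph{stable} if $\lim_i\lim_j d(x_i,y_j)=\lim_j\lim_i d(x_i,y_j)$ for all bounded sequences for which both sides exist.

Suppose $Z$ has a finite dimensional decomposition (FDD). For a finite interval $I\subset\N$, we write $P_I$ for the projection onto the coordinates in $I$, and $Q_m=P_{[1,m]}$. The FDD is \emph{bimonotone} if $\|P_I\|\leq1$ for all $I$, which can always be achieved by renorming. If $Z$ is reflexive, the FDD is shrinking, that is, $Q_m^*\varphi\to\varphi$ in norm for each $\varphi\in Z^*$. The Szlenk index is denoted by $Sz$. We will use the following three results.

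\begin{theorem}\label{quoted}
\
\begin{enumerate}[(a)]
\item \cite{DFJP} If $K$ is a relatively weakly compact subset of a Banach space $V$, there are a reflexive space $\Delta$ and an injective bounded linear operator $J:\Delta\to V$ with $K\subset J(B_\Delta)$.
\item \cite{Zi} Every separable, reflexive space is isomorphic to a subspace of a reflexive space with a basis.
\item \cite[Theorem 1.3]{Ca} For each $\alpha<\omega_1$, some separable, reflexive space contains an isomorphic copy of every member of $\mathcal{C}_\alpha$.
\end{enumerate}
\end{theorem}

Let $S$ be a set. For $f\in\ell_\infty(S)$ and an ultrafilter $p$ on $S$, principal or not, $f(p)$ denotes the limit of $f$ along $p$.

\begin{lemma}\label{weak}
Let $S$ be a set.
\begin{enumerate}[(a)]
\item A bounded sequence $(f_j)$ in $\ell_\infty(S)$ converges weakly to $f$ if and only if $f_j(p)\to f(p)$ for every ultrafilter $p$ on $S$.
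\item If $K_1,\ldots,K_m\subset\ell_\infty(S)$ are relatively weakly compact and $\psi:\R^m\to\R$ is continuous, then $\{\psi(f_1,\ldots,f_m):f_i\in K_i\}$ is relatively weakly compact. So is $\{f\circ\pi:f\in K_1\}\subset\ell_\infty(S')$, for any map $\pi:S'\to S$.
\item Let $K_1,K_2,\ldots\subset\ell_\infty(S)$ be relatively weakly compact. Suppose $(f_j)$ is weakly null whenever $f_j\in K_{n_j}$ and $n_1<n_2<\ldots$. Then $\bigcup_nK_n$ is relatively weakly compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the dominated convergence theorem, applied in $C(\beta S)=\ell_\infty(S)$. The first claim of (b) follows from (a) and the Eberlein--\v{S}mulian theorem, and the second holds because $f\mapsto f\circ\pi$ is a bounded linear operator. For (c), any sequence in the union has a subsequence which either lies in one $K_n$ or is as in the hypothesis.
\end{proof}

Let $M$ be a separable metric space, $(w_n)$ a dense sequence in $M$, and $r>0$. We call the function
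$$c(x)=\min\{n:d(x,w_n)\leq r\}$$
an $r$-\emph{labelling} of $M$ with \emph{centers} $(w_n)$. Removing earlier balls in this way is familiar from Aharoni's embedding theorem \cite{Ah}.

\begin{lemma}\label{label}
If $c$ is an $r$-labelling of $M$ and $c(x_j)\to\infty$, then $\liminf_jd(x,x_j)\geq r$ for every $x\in M$. Consequently, for each $r'<r$, some subsequence of $(x_j)$ has all mutual distances at least $r'$.
\end{lemma}

\begin{proof}
For fixed $n$ we eventually have $d(x_j,w_n)>r$. Hence $\liminf_jd(x,x_j)\geq r-d(x,w_n)$, and the first claim follows by density. The subsequence is then chosen recursively.
\end{proof}

\section{Interval Seminorms and Bump Systems}

Let $Z$ be a reflexive space with a bimonotone FDD. For $a\in Z$ and $\varphi\in Z^*$, define
$$[a,\varphi]=\sup\{|\varphi(P_Ia)|: I\subset\N\text{ a finite interval}\}.$$
This is the formula for the norm of $Z^V$ in \cite[Section 2]{Ca}, with $V=c_0$ and with the seminorm $|\varphi(\cdot)|$ in place of the norm of $Z$. It is a seminorm in each variable, and
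\begin{equation}\label{basic}
|\varphi(a)|\leq[a,\varphi]\leq\|a\|\|\varphi\|.
\end{equation}
Part (b) of the next lemma is the lower estimate gained by taking the supremum. It is false for $|\varphi(a)|$ itself. Part (a) says that weak continuity is not lost.

\begin{lemma}\label{twosided}
Let $Z$ be a reflexive space with a bimonotone FDD.
\begin{enumerate}[(a)]
\item On bounded sets, $[a,\varphi]$ is weakly continuous in each variable separately.
\item If $a_j\to a$ weakly, there are $\varepsilon_j\to0$ such that $[a_j,\varphi]\geq[a,\varphi]-\varepsilon_j\|\varphi\|$ for all $j$ and all $\varphi\in Z^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $m$, the function
$$[Q_ma,\varphi]=[a,Q_m^*\varphi]=\max_{I\subset[1,m]}|\varphi(P_Ia)|$$
is weakly continuous in each variable. By \eqref{basic}, it differs from $[a,\varphi]$ by at most
$$\min\bigl\{\|a-Q_ma\|\|\varphi\|,\ \|a\|\|\varphi-Q_m^*\varphi\|\bigr\}.$$
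Since the FDD is shrinking, this tends to $0$ uniformly when one variable is fixed and the other is bounded. This proves (a).

For (b), note that for every $m$,
$$[a_j,\varphi]\geq[Q_ma_j,\varphi]\geq[a,\varphi]-\|a-Q_ma_j\|\|\varphi\|.$$
Put $\varepsilon_j=\inf_m\|a-Q_ma_j\|$. As $Q_m$ has finite rank, $\limsup_j\varepsilon_j\leq\|a-Q_ma\|$ for each $m$. Thus $\varepsilon_j\to0$.
\end{proof}

Infimal convolution is the standard way to make a function Lipschitz, but in general it destroys weak convergence. For the functions above it does not.

\begin{lemma}\label{convolution}
Let $Z$ be as in Lemma \ref{twosided}, let $M$ be a metric space, let $(\varphi_y)_{y\in M}$ be any bounded family in $Z^*$, and let $\delta>0$. For $a\in Z$, define
$$h_a(x)=\inf_{y\in M}\bigl([a,\varphi_y]+\delta^{-1}d(x,y)\bigr),\qquad x\in M.$$
Then $h_a$ is non-negative, bounded and $\delta^{-1}$-Lipschitz, and $h_0=0$. If $a_j\to a$ weakly in $Z$, then $h_{a_j}\to h_a$ weakly in $\ell_\infty(M)$.
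\end{lemma}

\begin{proof}
Let $C=\sup_y\|\varphi_y\|$. Taking $y=x$ shows that $0\leq h_a\leq C\|a\|$, and $h_a$ is an infimum of $\delta^{-1}$-Lipschitz functions. Suppose $a_j\to a$ weakly and fix an ultrafilter $p$ on $M$. Lemma \ref{twosided}(b) gives $h_{a_j}\geq h_a-C\varepsilon_j$ on $M$, so
$$\liminf_jh_{a_j}(p)\geq h_a(p).$$

For the reverse inequality, fix $\varepsilon>0$. For each $x\in M$ choose $y(x)\in M$ with
$$[a,\varphi_{y(x)}]+\delta^{-1}d(x,y(x))\leq h_a(x)+\varepsilon.$$
Using the same point in the infimum which defines $h_{a_j}(x)$, we obtain
$$h_{a_j}(x)\leq h_a(x)+\varepsilon+[a_j,\varphi_{y(x)}]-[a,\varphi_{y(x)}].$$
Let $\varphi$ be the weak limit of $\varphi_{y(x)}$ along $p$. Weak continuity in the second variable yields
$$h_{a_j}(p)\leq h_a(p)+\varepsilon+[a_j,\varphi]-[a,\varphi].$$
Weak continuity in the first variable now gives $\limsup_jh_{a_j}(p)\leq h_a(p)+\varepsilon$. Therefore $h_{a_j}(p)\to h_a(p)$, and Lemma \ref{weak}(a) applies.
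\end{proof}

Let $M$ be a metric space and $0<\delta<R$. A $(\delta,R)$-\emph{bump system} on $M$ is a family $(k_z)_{z\in M}$ of functions from $M$ to $[0,1]$ such that
\begin{enumerate}[(i)]
\item $k_z(x)=1$ if $d(x,z)\leq\delta$,
\item $k_z(x)=0$ if $d(x,z)\geq R$,
\item $\{k_z:z\in M\}$ is relatively weakly compact in $\ell_\infty(M)$.
\end{enumerate}
No continuity is assumed. Condition (iv) of Theorem \ref{main1} says that $X$ has a bump system. By dilation, a Banach space with a $(\delta,R)$-bump system has a $(t\delta,tR)$-bump system for every $t>0$.

If $M$ is separable, $(k_z)$ is a $(\delta,R)$-bump system and $c$ is a $2R$-labelling, then
\begin{equation}\label{vanish}
c(z_j)\to\infty\quad\text{implies}\quad k_{z_j}\to0\text{ weakly}.
\end{equation}
Indeed, $k_{z_j}\to0$ pointwise by Lemma \ref{label}, and the sequence lies in a weakly compact set.

\begin{proposition}\label{smooth}
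If a separable metric space $M$ has a $(\delta,R)$-bump system, then it has a $(\delta/4,7R)$-bump system consisting of $(2/\delta)$-Lipschitz functions.
\end{proposition}

\begin{proof}
Let $(k_z)$ be the given system and let $M_0\subset M$ be countable and dense. Apply Theorem \ref{quoted}(a) to $\{k_z:z\in M_0\}$ to obtain $J:\Delta\to\ell_\infty(M)$, and put $a_z=J^{-1}k_z$ for $z\in M_0$. The family $(a_z)$ is bounded, and its closed span $\Delta_0$ is separable and reflexive. By Theorem \ref{quoted}(b), after an equivalent renorming we may regard $\Delta_0$ as a subspace of a reflexive space $Z$ with a bimonotone basis. Extend the functionals $a\mapsto(Ja)(y)$ from $\Delta_0$ to $Z$ by the Hahn--Banach theorem. This gives a bounded family $(\varphi_y)_{y\in M}$ in $Z^*$ with
$$\varphi_y(a_z)=k_z(y),\qquad z\in M_0,\ y\in M.$$
Let $h_a$ be defined as in Lemma \ref{convolution}.

Fix $z\in M_0$. If $d(z,y)\leq\delta$, then $[a_z,\varphi_y]\geq k_z(y)=1$ by \eqref{basic}. Otherwise $\delta^{-1}d(z,y)\geq1$. So $h_{a_z}(z)\geq1$, and hence $h_{a_z}\geq1/2$ on $B(z,\delta/2)$.

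Let $c$ be a $2R$-labelling of $M$ with centers $(w_n)$. Put
$$b_n(x)=\max\{0,\,4-R^{-1}d(x,w_n)\},\qquad g_z=\min\{1,\,2h_{a_z},\,b_{c(z)}\}\quad(z\in M_0).$$
Each $g_z$ is $(2/\delta)$-Lipschitz. Since $d(z,w_{c(z)})\leq2R$, we have $b_{c(z)}\geq1$ on $B(z,R)$, and $b_{c(z)}(x)=0$ when $d(x,z)\geq6R$. Thus $g_z=1$ on $B(z,\delta/2)$, and $g_z(x)=0$ when $d(x,z)\geq6R$.

We check that $\{g_z:z\in M_0\}$ is relatively weakly compact. By reflexivity and Lemma \ref{convolution}, the set $\{h_{a_z}:z\in M_0\}$ is relatively weakly compact. By Lemma \ref{weak}(b), so is $\{g_z:c(z)=n\}$ for each $n$. Now suppose $c(z_j)\to\infty$. By \eqref{vanish}, each weak cluster point $a\in\Delta_0$ of $(a_{z_j})$ satisfies $Ja=0$, so $a=0$. Hence $(a_{z_j})$ is weakly null, and so is $(h_{a_{z_j}})$ by Lemma \ref{convolution}. Since $0\leq g_{z_j}\leq2h_{a_{z_j}}$, Lemma \ref{weak}(a) shows that $(g_{z_j})$ is weakly null. Lemma \ref{weak}(c) now gives the claim.

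Finally, for $z\in M\setminus M_0$ choose $z'\in M_0$ with $d(z,z')\leq\delta/4$ and let $g_z=g_{z'}$.
\end{proof}

We next build a bump system on a whole Banach space from a map defined only on its ball. Translates of the map give infinitely many charts, and weak compactness has to hold across all of them. We achieve this by comparing two points in the chart belonging to the smaller of their labels.

\begin{proposition}\label{local}
Let $X$ be a separable Banach space, $Y$ a reflexive space and $u:B_X\to Y$ a map. Suppose that $\Omega_u(\delta)\leq1$ for some $\delta>0$ and that $\rho_u(1/4)\geq5$. Then $X$ has a bump system.
\end{proposition}

\begin{proof}
We may assume $X\neq\{0\}$. Since $B_X$ is bounded and convex, $u$ is bounded. Let $\eta=\min\{\delta/3,1/24\}$, and let $\pi:B_X\to B_X$ have countable range and satisfy $\|\pi(x)-x\|\leq\eta$. Replacing $u$ by $u\circ\pi$ and $\delta$ by $\eta$, we may assume that $Y$ is separable and that
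$$\delta\leq1/2,\qquad\Omega_u(\delta)\leq1,\qquad\rho_u(1/3)\geq5.$$
After adding a constant vector to $u$, we may also assume $\|u(x)\|\geq2$ for all $x\in B_X$.

Let $\{0\}=E_0\subset E_1\subset\ldots$ be finite dimensional subspaces of $Y$ with dense union. For $x\in B_X$, let $\tau(x)$ be the largest $m$ with $\dist(u(x),E_m)\geq2$. Choose $f(x)\in B_{Y^*}$ which vanishes on $E_{\tau(x)}$ and satisfies $\langle f(x),u(x)\rangle\geq2$. Then
\begin{equation}\label{close}
\langle f(x),u(y)\rangle\geq1\qquad\text{if }x,y\in B_X\text{ and }\|x-y\|\leq\delta.
\end{equation}
Let $c$ be a $\frac12$-labelling of $X$ with centers $(w_n)$. For $x\in B(w_n,1)$ put $u_n(x)=u(x-w_n)$ and $f_n(x)=f(x-w_n)$. For all other $x\in X$ put $u_n(x)=0$ and $f_n(x)=0$.

We claim that for each $n\in\N$ and $v\in Y$,
\begin{equation}\label{tails}
\langle f_n(x),v\rangle\to0\qquad\text{as }c(x)\to\infty.
\end{equation}
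Since $\bigcup_mE_m$ is dense, it suffices to show that $\tau(x_j-w_n)\to\infty$ whenever $x_j\in B(w_n,1)$ and $c(x_j)\to\infty$. If this fails, then after passing to a subsequence there are $m$ and $v_j\in E_m$ with $\|u_n(x_j)-v_j\|<2$ for all $j$. By Lemma \ref{label}, we may also assume $\|x_i-x_j\|\geq1/3$ for $i\neq j$. Then $\|v_i-v_j\|\geq5-4=1$ for $i\neq j$. This is impossible for a bounded sequence in $E_m$, and \eqref{tails} follows.

For $z,x\in X$, define
$$\kappa_z(x)=\begin{cases}\langle f_{c(x)}(z),u_{c(x)}(x)\rangle&\text{if }c(x)\leq c(z),\\[2pt] \langle f_{c(z)}(x),u_{c(z)}(z)\rangle&\text{if }c(x)>c(z).\end{cases}$$
These functions are uniformly bounded. If $\|x-z\|\leq\delta$ and $n=\min\{c(x),c(z)\}$, then $x$ and $z$ both lie in $B(w_n,1)$. Hence $\kappa_z(x)\geq1$ by \eqref{close}.

Fix $m$. For $z$ with $c(z)=m$, the function $\kappa_z$ is the image of
$$(f_1(z),\ldots,f_m(z),u_m(z))\in(Y^*)^m\oplus Y$$
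under a bounded linear operator into $\ell_\infty(X)$ which depends only on $m$. The domain is reflexive, so $\{\kappa_z:c(z)=m\}$ is relatively weakly compact.

Next, suppose $c(z_j)\to\infty$, and let $p$ be an ultrafilter on $X$. Assume first that $c$ takes a constant value $n$ on some member of $p$. Let $v$ be the weak limit of $u_n$ along $p$. As soon as $c(z_j)\geq n$, we have $\kappa_{z_j}(p)=\langle f_n(z_j),v\rangle$, and this tends to $0$ by \eqref{tails}. In the remaining case, $c\to\infty$ along $p$. Then for each $j$, with $m=c(z_j)$, \eqref{tails} gives
$$\kappa_{z_j}(p)=\lim_{x\to p}\langle f_m(x),u_m(z_j)\rangle=0.$$
By Lemma \ref{weak}(a), $(\kappa_{z_j})$ is weakly null.

Now put
$$k_z=\min\bigl\{|\kappa_z|,\,1_{B(w_{c(z)},1)}\bigr\}.$$
By the last two paragraphs and Lemma \ref{weak}, this family is relatively weakly compact. Since $\|z-w_{c(z)}\|\leq1/2$, we have $k_z=1$ on $B(z,\delta)$, and $k_z(x)=0$ when $\|x-z\|\geq2$. So $(k_z)$ is a $(\delta,2)$-bump system.
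\end{proof}

The last result of this section turns Lipschitz bumps into an embedding. The idea of applying Theorem \ref{quoted}(a) to a weakly compact set of difference quotients is taken from the embedding of stable spaces in \cite[Theorem 2.1]{K}; see also \cite{BaL}. Cutting off on dyadic annuli is likewise a known device \cite{K04,Ba}.

\begin{proposition}\label{embed}
Suppose the Banach space $X$ has a bump system consisting of Lipschitz functions with a common Lipschitz constant, and let $\gamma$ be a gauge. Then there are a reflexive space $Y$, a constant $C$ and a map $\Phi:X\to Y$ such that
$$\|x-y\|\leq\|\Phi(x)-\Phi(y)\|\leq C\gamma(\|x-y\|),\qquad x,y\in X.$$
\end{proposition}

\begin{proof}
After a dilation, we have a $(\delta,1)$-bump system $(g_z)$ of $L$-Lipschitz functions, for some $\delta$ and $L$. We define continuous functions $\lambda_n:[0,\infty)\to[0,1]$ as follows. The function $\lambda_0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $n\geq1$, $\lambda_n$ equals $1$ on $[2^{n-1},2^n]$ and $0$ outside $(2^{n-2},2^{n+1})$. On the remaining intervals they are affine. Then $\lambda_n$ is $2^{2-n}$-Lipschitz, and at each point at most three of the $\lambda_n$ are non-zero.

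For $n\geq0$, let $\mathcal{G}_n$ be the set of functions
$$x\mapsto\lambda_n(\|x\|)\,2^lg_z(2^{-l}x),\qquad z\in X,\ l\in\mathbb{Z},\ l\leq n+1.$$
All these functions are $(L+8)$-Lipschitz. Each $\mathcal{G}_n$ is relatively weakly compact in $\ell_\infty(X)$. Indeed, this holds for each fixed $l$ by Lemma \ref{weak}(b), and the supremum norms tend to $0$ as $l\to-\infty$.

Let $\Gamma=\{(x,y)\in X^2:x\neq y\}$. For a Lipschitz function $g$ on $X$, define $Dg\in\ell_\infty(\Gamma)$ by
$$Dg(x,y)=\frac{g(x)-g(y)}{\gamma(\|x-y\|)}.$$
We show that the bounded set $K=\bigcup_nD\mathcal{G}_n$ is relatively weakly compact.

First fix $n$, and suppose $g_j\in\mathcal{G}_n$ converge weakly in $\ell_\infty(X)$ to $g$. Then $g$ is also $(L+8)$-Lipschitz. Let $p$ be an ultrafilter on $\Gamma$, and let $p_1,p_2$ be its images under the coordinate maps. If $\|x-y\|\to0$ along $p$, then $Dg_j(p)=Dg(p)=0$, because $t/\gamma(t)\to0$. Otherwise $1/\gamma(\|x-y\|)$ has a finite limit $s$ along $p$, and
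$$Dg_j(p)=s\bigl(g_j(p_1)-g_j(p_2)\bigr)\to s\bigl(g(p_1)-g(p_2)\bigr)=Dg(p).$$
So $Dg_j\to Dg$ weakly, and $D\mathcal{G}_n$ is relatively weakly compact. Next suppose $g_j\in\mathcal{G}_{n_j}$ with $n_1<n_2<\ldots$. At each point of $\Gamma$, at most six of the $Dg_j$ are non-zero. Hence $\sum_j|Dg_j(p)|\leq6(L+8)$ for every ultrafilter $p$, and $(Dg_j)$ is weakly null. By Lemma \ref{weak}(c), $K$ is relatively weakly compact.

Let $V$ be the closed span of $K$. Define $e_x\in V^*$ by $e_0=0$ and $e_x(v)=\gamma(\|x\|)v(x,0)$ for $x\neq0$. For $x\neq y$, the identity
\begin{equation}\label{eval}
(e_x-e_y)(v)=\gamma(\|x-y\|)\,v(x,y)
\end{equation}
holds for $v\in K$, and therefore for all $v\in V$. Take $J:\Delta\to V$ as in Theorem \ref{quoted}(a), and put $Y=\Delta^*$ and $\Phi(x)=2J^*e_x$. By \eqref{eval}, the upper estimate holds with $C=2\|J\|$. Since $K\subset J(B_\Delta)$, we also have
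\begin{equation}\label{lower}
\|\Phi(x)-\Phi(y)\|\geq2|g(x)-g(y)|\qquad\text{for all }g\in\textstyle\bigcup_n\mathcal{G}_n.
\end{equation}

Let $x\neq y$, with $\|y\|\leq\|x\|$. Let $n\geq0$ be the least integer with $\|x\|\leq2^n$, so that $\lambda_n(\|x\|)=1$. Choose $l$ with $2^l\leq\|x-y\|<2^{l+1}$. Then $l\leq n+1$. The member of $\mathcal{G}_n$ given by this $l$ and by $z=2^{-l}x$ takes the value $2^l$ at $x$ and vanishes at $y$. By \eqref{lower}, $\|\Phi(x)-\Phi(y)\|\geq2^{l+1}>\|x-y\|$.
\end{proof}

\section{Ordinal Indices}

For a well-founded rooted tree $T$, the rank of a node is defined recursively as the supremum of $r+1$ over the ranks $r$ of its immediate successors. The \emph{order} $o(T)$ is the rank of the root. If $T$ is countable, so is $o(T)$. An $\ell_\infty$-\emph{tree} in a Banach space $X$ is a well-founded tree of finite sequences $(v_1,\ldots,v_n)$ in $X$, closed under initial segments, each of which is isometrically equivalent to the unit vector basis of $\ell_\infty^n$.

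We write $[A]^k$ for the set of $k$-element subsets of $A\subset\N$, listed in increasing order. The sets $\sigma,\tau\in[\N]^k$ \emph{interlace} if $\sigma_1\leq\tau_1\leq\sigma_2\leq\ldots\leq\sigma_k\leq\tau_k$, or if this holds with $\sigma$ and $\tau$ exchanged. We write $\sigma<\tau$ if $\sigma_k<\tau_1$. We need Kalton's concentration theorem.

\begin{theorem}[\cite{K}; see also {\cite[Section 4]{GLZ}}]\label{kalton}
Let $W$ be reflexive, and let $f:[\N]^k\to W$ satisfy $\|f(\sigma)-f(\tau)\|\leq1$ whenever $\sigma$ and $\tau$ interlace. For each $\varepsilon>0$ there is an infinite $A\subset\N$ such that $\|f(\sigma)-f(\tau)\|\leq2+\varepsilon$ for all $\sigma,\tau\in[A]^k$.
\end{theorem}

The next proof is a variant of Bourgain's index argument \cite{Bo}, which was adapted to coarse embeddings by Baudier, Lancien, Motakis and Schlumprecht \cite{BLMS}.

\begin{proposition}\label{index}
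For every separable, reflexive space $W$ there is $\beta<\omega_1$ with the following property. If a Banach space $X$ embeds coarsely or uniformly into $W$, then every $\ell_\infty$-tree in $X$ has order less than $\beta$.
\end{proposition}

\begin{proof}
Fix a countable dense set $W_0\subset W$. For $k\in\N$, let $\mathcal{T}_k$ be the set of pairs $(n,f)$, where $n\geq0$ and $f:[\{1,\ldots,n\}]^k\to W_0$ satisfies
\begin{align*}
\|f(\sigma)-f(\tau)\|&\leq1\quad\text{if }\sigma,\tau\text{ interlace},\\
\|f(\sigma)-f(\tau)\|&\geq4\quad\text{if }\sigma<\tau.
\end{align*}
Ordered by extension, $\mathcal{T}_k$ is a countable tree. An infinite branch would contradict Theorem \ref{kalton}, so $\mathcal{T}_k$ is well-founded. Choose $\beta<\omega_1$ greater than every $o(\mathcal{T}_k)$.

Let $u:X\to W$ be a coarse or uniform embedding. There are $k\in\N$ and $F:X\to W$ with $\Omega_F(1)\leq1/2$ and $\rho_F(k)\geq5$. In the coarse case, take $F=su$ with $s>0$ small, and then $k$ large. In the uniform case, take $F(x)=su(x/k)$ with $s\rho_u(1)\geq5$ and $k$ large. Moving each value by at most $1/4$, we obtain $F:X\to W_0$ with $\Omega_F(1)\leq1$ and $\rho_F(k)\geq4$.

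Let $T$ be an $\ell_\infty$-tree in $X$. For $(v_1,\ldots,v_n)\in T$ and $\sigma\in[\{1,\ldots,n\}]^k$, put
$$v_\sigma=\sum_{j=1}^n|\{i\in\sigma:i\geq j\}|\,v_j.$$
Then $\|v_\sigma-v_\tau\|\leq1$ if $\sigma,\tau$ interlace, and $\|v_\sigma-v_\tau\|=k$ if $\sigma<\tau$. Thus $(v_1,\ldots,v_n)\mapsto(n,\sigma\mapsto F(v_\sigma))$ maps $T$ into $\mathcal{T}_k$, preserving the root and immediate successors. It follows that $o(T)\leq o(\mathcal{T}_k)<\beta$.
\end{proof}

Following Szlenk's construction \cite{Sz}, define spaces $Z_\beta$ for $\beta<\omega_1$ by
$$Z_0=\{0\},\qquad Z_{\beta+1}=\R\oplus_\infty Z_\beta,\qquad Z_\lambda=\Bigl(\bigoplus_{\beta<\lambda}Z_\beta\Bigr)_{\ell_2}\quad(\lambda\text{ a limit ordinal}).$$

\begin{lemma}\label{examples}
Each $Z_\beta$ is separable, reflexive and stable, and contains an $\ell_\infty$-tree of order $\beta$.
\end{lemma}

\begin{proof}
We use induction. Separability and reflexivity are clear. Stability passes from $Z_\beta$ to $\R\oplus_\infty Z_\beta$, because we may pass to subsequences along which the real coordinates converge. It passes to $\ell_2$-sums by \cite[Theorem II.1]{KM}. For the trees, let $T_0=\{\varnothing\}$. Let $T_{\beta+1}$ consist of the empty sequence and all $(e,v_1,\ldots,v_n)$ with $(v_1,\ldots,v_n)\in T_\beta$, where $e=(1,0)$. For a limit ordinal $\lambda$, let $T_\lambda$ be the union of the $T_\beta$, $\beta<\lambda$, each placed in its own summand. Then $T_\beta$ is an $\ell_\infty$-tree and $o(T_\beta)=\beta$.
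\end{proof}

\section{Main Theorems}

\begin{proof}[Proof of Theorem \ref{main1}]
With $\gamma(t)=\max\{t,t^{1/2}\}$, the map in (v) is both a uniform and a coarse Lipschitz embedding. So (v) implies (i) and (ii). Clearly (ii) implies (iii).

Assume (i), and let $u$ be a coarse embedding of $X$ into a reflexive space. Multiplying $u$ by a positive scalar, we may assume $\Omega_u(1)\leq1$. Choose $s>0$ with $\rho_u(s/4)\geq5$. The map $x\mapsto u(sx)$ on $B_X$ satisfies the hypotheses of Proposition \ref{local} with $\delta=1/s$, and (iv) follows.

Assume (iii), and let $u$ be a uniform embedding of $B_X$ into a reflexive space. Multiplying $u$ by a scalar, we may assume $\rho_u(1/4)\geq5$. By uniform continuity, $\Omega_u(\delta)\leq1$ for some $\delta>0$. Again Proposition \ref{local} gives (iv).

Finally, assume (iv). Proposition \ref{smooth} gives a bump system with a common Lipschitz constant, and Proposition \ref{embed} gives $\Phi$. Since $\Phi$ is continuous, the closed span of its range is separable. Thus (v) holds.
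\end{proof}

\begin{remark}
The gauge in (v) cannot be replaced by $\gamma(t)=t$. A separable Banach space which embeds bi-Lipschitzly into a reflexive space is reflexive \cite[Chapter 7]{BeL}, whereas $\ell_1$ satisfies (iii). We also note two limits of the argument. It changes the target, so it says nothing about embeddings into one fixed space. It uses the separability of $X$ in both Proposition \ref{smooth} and Proposition \ref{local}, and we make no claim about non-separable spaces.
\end{remark}

\begin{remark}
Hypotheses weaker than (i) and (ii) suffice. Suppose $X\neq\{0\}$ is separable, $Y$ is reflexive, and $u:X\to Y$ satisfies
$$6\,\Omega_u(\delta)<\inf\{\|u(x)-u(y)\|:\|x-y\|=t\}$$
for some $\delta,t>0$. This holds for coarse solvent maps and for uniformly continuous almost uncollapsed maps, in the terminology of \cite[Section 3]{BS}. Normalize so that $\Omega_u(\delta)=1$. Choose a finite set $\Lambda\subset[t/2,4t]$ such that for each $s\in[1/4,2]$ some $\lambda\in\Lambda$ has $|\lambda s-t|\leq\delta$. Define $U(x)=(u(\lambda x))_{\lambda\in\Lambda}$ for $x\in B_X$, with values in a finite $\ell_\infty$-sum of copies of $Y$. Then $\Omega_U(\delta/(4t))\leq1$ and $\rho_U(1/4)\geq6-1=5$. By Proposition \ref{local}, $X$ satisfies the conditions of Theorem \ref{main1}.
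\end{remark}

\begin{proof}[Proof of Theorem \ref{main2}]
(a) Let $q:X\to X/X_0$ be the quotient map. By Theorem \ref{main1} and dilation, $X_0$ has an $(8\eta,1)$-bump system $(k'_y)$ for some $0<\eta<1/8$. Likewise, $X/X_0$ has a $(\delta,\eta)$-bump system $(k''_w)$ for some $0<\delta<\eta$. Let $c$ be a $2\eta$-labelling of $X/X_0$ with centers $(w_n)$, and choose $x_n\in X$ with $qx_n=w_n$. For each $n$, choose any map $\pi_n:X\to X_0$ such that
$$\|x-x_n-\pi_n(x)\|\leq\|qx-w_n\|+\eta,\qquad x\in X.$$
For $z\in X$ and $n=c(qz)$, define
$$k_z(x)=\min\bigl\{k''_{qz}(qx),\ k'_{\pi_n(z)}(\pi_n(x))\bigr\}.$$

If $\|qx-qz\|\leq\eta$, then $\|qz-w_n\|\leq2\eta$ and $\|qx-w_n\|\leq3\eta$. Therefore
\begin{equation}\label{fiber}
\bigl|\,\|\pi_n(x)-\pi_n(z)\|-\|x-z\|\,\bigr|\leq7\eta.
\end{equation}
If $\|x-z\|\leq\delta$, then $k''_{qz}(qx)=1$ and \eqref{fiber} gives $\|\pi_n(x)-\pi_n(z)\|\leq8\eta$, so $k_z(x)=1$. If $k_z(x)>0$, then $\|qx-qz\|<\eta$ and $\|\pi_n(x)-\pi_n(z)\|<1$, so \eqref{fiber} gives $\|x-z\|<2$.

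For each $n$, the set $\{k_z:c(qz)=n\}$ is relatively weakly compact by Lemma \ref{weak}(b). If $c(qz_j)\to\infty$, then $(k''_{qz_j}\circ q)$ is weakly null by \eqref{vanish}, and hence so is $(k_{z_j})$. By Lemma \ref{weak}(c), $(k_z)$ is a $(\delta,2)$-bump system on $X$, which is condition (iv).

(b) It is known that such a lattice satisfies (iii) \cite{K}. The reason is that the $2$-convexification of $X$ has no sublattice isomorphic to $c_0$ or $\ell_1$, so it is reflexive, and the Mazur map $x\mapsto\operatorname{sign}(x)|x|^{1/2}$ is a uniform homeomorphism between the two unit balls.

(c) By \cite{Ray}, the noncommutative Mazur map is a uniform homeomorphism from the unit ball of the predual $L_1(\mathcal{M})$ of a von Neumann algebra $\mathcal{M}$ onto the unit ball of the Hilbert space $L_2(\mathcal{M})$. So (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
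By Theorem \ref{quoted}(c), there is a separable, reflexive space $W$ containing an isomorphic copy of each member of $\mathcal{C}_\alpha$. Let $\beta$ be the ordinal which Proposition \ref{index} assigns to $W$. By Lemma \ref{examples}, $Z_\beta$ is separable, reflexive and stable, and contains an $\ell_\infty$-tree of order $\beta$. Hence $Z_\beta$ embeds neither coarsely nor uniformly into $W$, nor therefore into any member of $\mathcal{C}_\alpha$.
\end{proof}

\begin{remark}
To deduce the answer to \cite[Problem 2]{Ba}, suppose a separable space embeds uniformly into a reflexive space which is asymptotically uniformly smooth and asymptotically uniformly convex. The closed span of the range is separable and has the same three properties, so it belongs to $\mathcal{C}_1$ (see \cite{BKL}). The space given by Theorem \ref{main3} for $\alpha=1$ admits no such embedding.

If stability is not required, the dual of the generalized Baernstein space $X_\beta^2$ of \cite{Ca} may be used in place of $Z_\beta$. Indeed, the sequences $(e_i^*)_{i\in E}$, with $E$ in the Schreier family $\mathcal{S}_\beta$, form an $\ell_\infty$-tree of order $\omega^\beta\geq\beta$ in that space.
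\end{remark}

\end{document}
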